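\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newenvironment{duplicate}[1]{\par\medskip\noindent\textbf{Theorem~\ref{#1}.}\ \itshape}{\par\medskip}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Confdim}{Confdim}

\title{Poincar\'e exponent less than two forces hyperbolicity}
\author{Claude}
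\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely presented group is hyperbolic if, for some $p<2$, its $L^p$-Poincar\'e profile is at most that of a tree. The exponent is sharp, and the groups that occur are exactly the hyperbolic groups whose boundary has conformal dimension less than $2$. This settles an $L^p$ analogue of a question of Hume and Mackay on separation profiles. The proof rests on a gap theorem: if the effective resistance in a finitely presented group grows faster than the logarithm of the distance, then it grows linearly and the group is hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

Many criteria for hyperbolicity are gap theorems. They say that a group which fails to be hyperbolic must fail by a definite amount. The model is Gromov's theorem that a subquadratic Dehn function is linear \cite{Gro87}. More recently, Hume and Mackay \cite{HM20} found long undistorted cycles in every non-hyperbolic graph. Hughes, Nairne and Spriano \cite{HNS} found long locally quasigeodesic loops in every non-hyperbolic geodesic space, and showed that hyperbolic groups are the only groups whose languages of rational quasigeodesics are all regular.

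For a finitely presented group one hopes for much more than a loop: a non-hyperbolic group should contain something at least as substantial as the Euclidean plane. This is false for subgroups, since there are non-hyperbolic groups without Baumslag--Solitar subgroups which are finitely presented \cite{Bra}, and even of type $F$ \cite{IMM}. We show that it is true for the connectivity of finite subgraphs, as measured by the Poincar\'e profiles $\Lambda^p$ of Hume, Mackay and Tessera \cite{HMT20}. These record the best $L^p$-Poincar\'e inequality satisfied by a subgraph of a given size. The $3$-regular tree has profile $r^{1-1/p}$, which explains the following definition from \cite{HMT22,HM25}.

\begin{defn}
The \emph{Poincar\'e exponent}, or critical exponent, of a finitely generated group $G$ is
\[p_\Lambda(G)=\inf\{p\geq 1 : \Lambda^p_G(r)\lesssim r^{1-1/p}\}.\]
\end{defn}

Free groups have exponent $1$, and $\ZZ^d$ has exponent $d$. Our main theorem says that $\ZZ^2$ has the smallest exponent of all non-hyperbolic finitely presented groups.

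\begin{thm}\label{thm.main}
A finitely presented group $G$ with $p_\Lambda(G)<2$ is hyperbolic.
\end{thm}

No assumption is made on torsion, dimension or the Dehn function. We can moreover say exactly which groups lie below the threshold. Write $R(x,y)$ for the free effective resistance between two vertices of a Cayley graph, where each edge is a unit resistor.

\begin{thm}\label{thm.class}
For an infinite finitely presented group $G$, the following are equivalent.
\begin{enumerate}[(1)]
\item $p_\Lambda(G)<2$.
\item $R(1,g)/\log|g|\to\infty$ as $|g|\to\infty$.
\item There is $c>0$ such that $R(1,g)\geq c|g|$ for all $g\in G$.
\item $G$ is hyperbolic and $\partial G$ has conformal dimension less than $2$.
\end{enumerate}
\end{thm}

The implication from (4) to (1) is due to Hume, Mackay and Tessera \cite{HMT22}. Once $G$ is known to be hyperbolic with linear resistance, the bound on the conformal dimension is a short deduction from work of Bourdon and Kleiner \cite{BK}. Our contribution is that (1) and (2), which presuppose no negative curvature, each force this situation.

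The link between the conditions is a theorem about graphs which needs no group action. Call a connected graph \emph{triangulated} if each of its cycles is a sum of triangles modulo $2$. Every finitely presented group has a triangulated Cayley graph.

\begin{thm}\label{thm.gap}
Let $\Gamma$ be a triangulated graph with degrees at most $\Delta$.
\begin{enumerate}[(a)]
\item The metric $R$ on the vertices of $\Gamma$ is $\Delta$-hyperbolic.
\item If $R(x,y)/\log d(x,y)\to\infty$ as $d(x,y)\to\infty$, then $\Gamma$ is hyperbolic and $R\geq cd$ for some $c>0$.
\end{enumerate}
\end{thm}

Part (b) is sharp, because resistance in $\ZZ^2$ grows logarithmically. Part (a) is a discrete form of the length--area argument from complex analysis. It uses the connectedness of level sets, a relative of the theorem of Babson and Benjamini on cutsets in finitely presented groups \cite{BB}. Part (b) combines (a) with the loops of \cite{HNS} and with Gromov's principle that distortion in a hyperbolic space is either linear or at least exponential.

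To prove Theorem~\ref{thm.main} we show that resistance is linear. In the non-amenable case, we turn the bound on the profile into the following statement: every probability measure with small atoms sees a definite oscillation of some function whose gradient has $\ell^p$-norm at most one. We apply this twice to the flux of an electrical current. The first application shows that $R$-balls are finite. The second shows that a unit current puts a definite amount of flow through a single edge in every unit interval of voltage. Such edges lie close to $R$-geodesics, and linearity follows.

\subsection*{A question of Hume and Mackay}
The profile $\Lambda^1$ is equivalent to the separation profile $\sep$ of Benjamini, Schramm and Tim\'ar \cite{BST}. In \cite{HM20}, Hume and Mackay ask whether a finitely presented group with $\sep_G(r)=o(r^{1/2})$ must be hyperbolic, and they prove this when the Dehn function is at most quadratic. This is the closest earlier work to ours.

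If $p_\Lambda(G)<2$ then $\sep_G(r)\lesssim r^\alpha$ for some $\alpha<1/2$. So Theorem~\ref{thm.main} answers the version of their question in which the comparison with $\ZZ^2$ is made through the Poincar\'e exponent. We do not settle the question for the separation profile itself.

Since $p_\Lambda$ is monotone under regular maps, Theorem~\ref{thm.class} has the following immediate consequence.

\begin{corollary}
Let $H$ be a hyperbolic group with $\Confdim\partial H<2$. If an infinite finitely presented group $G$ admits a regular map to $H$, then $G$ is hyperbolic and $\Confdim\partial G<2$.
\end{corollary}

This should be compared with Gersten's theorem on subgroups of two-dimensional hyperbolic groups \cite{Ger}, and with its extension to coarse embeddings by Kropholler and Pengitore \cite{KP}.

\subsection*{Structure of the paper}
Section~\ref{sec.background} fixes notation and states the results that we quote. The proofs occupy Section~\ref{sec.proofs}: Theorem~\ref{thm.gap} is proved in Section~\ref{sec.gap}, Theorem~\ref{thm.main} in Section~\ref{sec.profiles}, and Theorem~\ref{thm.class} in Section~\ref{sec.class}.

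\section{Background}\label{sec.background}

\subsection{Graphs and hyperbolicity}
Throughout, $\Gamma$ is a connected simple graph with vertex set $V$, path metric $d$, and degrees at most $\Delta$. Let $X$ be the $2$-complex obtained by filling in all the triangles of $\Gamma$. Then $\Gamma$ is triangulated if and only if $H_1(X;\FF_2)=0$.

If $G$ is finitely presented, then the non-trivial elements of a large ball form a generating set with triangulated Cayley graph. This is our only use of finite presentation, so the theorems also hold for groups of type $FP_2$ over $\FF_2$.

In a metric space $(Y,\rho)$, put $(y|z)_x=\frac12(\rho(x,y)+\rho(x,z)-\rho(y,z))$. The space, which need not be geodesic, is \emph{$\delta$-hyperbolic} if
\[(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta\]
for all $w,x,y,z$. Repeated halving then gives
\begin{equation}\label{eq.chain}
(x_0|x_n)_w\geq\min_{0\leq k<n}(x_k|x_{k+1})_w-\delta\lceil\log_2 n\rceil .
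\end{equation}
We use one direction of the criterion of Hughes, Nairne and Spriano. For graphs, \cite[Proposition~5.1]{HM20} would serve equally well.

\begin{thm}[{\cite[Theorem~1.4]{HNS}}]\label{thm.loops}
Let $Y$ be a non-hyperbolic geodesic space and let $L>0$. There is a loop $\gamma\colon[0,a]\to Y$ with $a>L$ such that
\[\tfrac13|s-t|\leq d(\gamma(s),\gamma(t))\leq 3|s-t|\qquad\text{whenever }|s-t|\leq L.\]
\end{thm}

\subsection{Poincar\'e profiles}
Orient each edge $e$ from $e^-$ to $e^+$, and put $\nabla f(e)=f(e^+)-f(e^-)$. Norms and inner products of gradients do not depend on the orientation. For a finite graph $\Omega$ with $|\Omega|\geq 2$ vertices, let $h^p(\Omega)$ be the minimum of $\|\nabla f\|_p/\|f\|_p$ over the non-zero functions $f$ on its vertices with sum zero. Then
\[\Lambda^p_\Gamma(r)=\sup\{|\Omega|\,h^p(\Omega):\Omega\text{ a subgraph of }\Gamma,\ |\Omega|\leq r\}.\]
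The value $\sep_\Gamma(r)$ is the least $k$ such that every subgraph $\Omega$ with $|\Omega|\leq r$ can be cut into components of size at most $|\Omega|/2$ by deleting at most $k$ vertices. We write $f\lesssim g$ if $f(r)\leq Cg(Cr+C)+C$ for some $C$. A map between graphs is \emph{regular} if it is Lipschitz and its fibres have bounded cardinality.

We need the following facts about graphs of bounded degree.
\begin{enumerate}[(P1)]
\item If there is a regular map $\Gamma'\to\Gamma$, then $\Lambda^p_{\Gamma'}\lesssim\Lambda^p_\Gamma$ \cite[Theorem~1]{HMT20}.
\item We have $\sep_\Gamma\lesssim\Lambda^p_\Gamma$ for $1\leq p<\infty$ \cite[Propositions~3 and~5]{HMT20}.
\item We have $\Lambda^p_\Gamma(r)\lesssim r^{1-1/p}$ for every finite $p>p_\Lambda(\Gamma)$ \cite[Section~2]{HM25}.
\end{enumerate}

\subsection{Conformal dimension}
For a non-elementary hyperbolic group $G$, the number $\Confdim\partial G$ is the infimum of the dimensions of the Ahlfors regular spaces quasisymmetric to $\partial G$. We set it equal to $0$ for elementary groups. For an infinite hyperbolic group $G$ the following hold.
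\begin{enumerate}[(C1)]
\item We have $p_\Lambda(G)\leq\max\{1,\Confdim\partial G\}$. See \cite[Theorem~5.16]{HMT22}, and \cite[Theorem~9]{HMT20} for virtually free groups.
\item Suppose that $G$ is one-ended. Then $p>\Confdim\partial G$ if and only if the points of $\partial G$ are separated by the continuous functions $f\colon G\cup\partial G\to\RR$ with $\|\nabla f\|_p<\infty$ \cite[Theorem~3.8]{BK}.
\item Suppose that $G$ is the fundamental group of a finite graph of groups with finite edge groups. Then $\Confdim\partial G$ is the maximum of $\Confdim\partial H$ over the vertex groups $H$ \cite[Theorem~1.3]{CM}.
\end{enumerate}

\subsection{Effective resistance}
The material here is standard; see \cite[Chapter~9]{LP}. A function $f\colon V\to\RR$ has \emph{finite energy} if $\|\nabla f\|_2<\infty$. The \emph{free effective resistance} is
\[R(x,y)=\sup\{|f(x)-f(y)|^2:\|\nabla f\|_2\leq 1\}.\]
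For $x\neq y$ we have $1/\Delta\leq R(x,y)\leq d(x,y)$. On a finitely generated group, a change of generating set changes $R$ by at most a bounded factor. \emph{From now on, Gromov products are taken with respect to $R$.}

Functions of finite energy modulo constants form a Hilbert space. So there is a unique such function $u=u_{xy}$, the \emph{potential} from $x$ to $y$, with $u(x)=0$ and
\begin{equation}\label{eq.potential}
\langle\nabla u,\nabla f\rangle=f(y)-f(x)\qquad\text{for every $f$ of finite energy.}
\end{equation}
For a closed interval $I$ of length $|I|$, let $f_I$ denote the composition of $f$ with the nearest point projection $\RR\to I$. We say that an edge \emph{crosses} $t$ if $t$ lies strictly between the values of $u$ at its endpoints.

\begin{lemma}\label{lem.potential}
Let $u=u_{xy}$.
\begin{enumerate}[(i)]
\item We have $u(z)=(y|z)_x$ for all $z\in V$. In particular $u(y)=R(x,y)$.
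\item We have $0\leq u\leq R(x,y)$. For $0<t<R(x,y)$, the sets $\{u<t\}$ and $\{u>t\}$ span connected subgraphs.
\item If $I\subseteq[0,R(x,y)]$, then $\|\nabla u_I\|_2^2\leq\langle\nabla u,\nabla u_I\rangle=|I|$.
\item For almost every $t\in[0,R(x,y)]$, the sum of $|\nabla u(e)|$ over the edges $e$ crossing $t$ equals $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq.potential} we have $\|\nabla u_{xy}\|_2^2=R(x,y)$ and $u_{xy}(z)=\langle\nabla u_{xy},\nabla u_{xz}\rangle$, and also $\nabla u_{xz}-\nabla u_{xy}=\nabla u_{yz}$. Expanding the squared norm of the last identity gives (i).

Let $t\in\RR$, and suppose that $W$ is a component of $\{u>t\}$ not containing $y$. Put $f=(u-t)\one_W$. On each edge $\nabla f$ lies between $0$ and $\nabla u$, so
\[\|\nabla f\|_2^2\leq\langle\nabla u,\nabla f\rangle=-f(x)\leq 0.\]
This is absurd, because $f$ is not constant. Thus $\{u>t\}$ is either empty, or connected and contains $y$. The same argument applies to $\{u<t\}$ and $x$, and (ii) follows.

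For (iii), note that $\nabla u_I$ lies between $0$ and $\nabla u$, and apply \eqref{eq.potential}. The integral over $I$ of the sum in (iv) is $\langle\nabla u,\nabla u_I\rangle=|I|$. As $I$ is arbitrary, (iv) follows.
\end{proof}

By (i) and (ii), Gromov products are non-negative, so $R$ is a metric. It follows from (i) that $|\nabla u_{xy}|\leq 1$ on every edge.

\section{Proofs of the results}\label{sec.proofs}

\subsection{A gap for effective resistance}\label{sec.gap}
In this subsection $\Gamma$ is triangulated. We extend functions on $V$ affinely over the simplices of $X$. Given a potential $u$, we write $L_t=u^{-1}(t)\subseteq X$. For a triangle $\sigma$, let $\osc_\sigma f=\max_\sigma f-\min_\sigma f$.

\begin{lemma}\label{lem.area}
Let $u=u_{xy}$, let $f\colon V\to\RR$, and let $I\subseteq[0,R(x,y)]$ and $J\subseteq\RR$ be closed intervals. Let $m(t)$ be the sum of $\osc_\sigma f_J$ over the triangles $\sigma$ that meet $L_t$. For almost every $t\in I$, the set $L_t$ is connected and $|f(L_t)\cap J|\leq m(t)$. Moreover, if $p,q\in(1,\infty)$ are conjugate exponents, then
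\[\int_I m(t)\,dt\leq\Delta\,\|\nabla u_I\|_q\,\|\nabla f_J\|_p .\]
\end{lemma}

\begin{proof}
Take $t\in I\setminus u(V)$. Each point of $X^+=u^{-1}[t,\infty)$ is joined within $X^+$ to a vertex at which $u>t$. So $X^+$ is path connected by Lemma~\ref{lem.potential}(ii), and likewise so is $X^-=u^{-1}(-\infty,t]$. After subdividing $X$, these are subcomplexes with union $X$ and intersection $L_t$. With coefficients in $\FF_2$, the Mayer--Vietoris sequence
\[0=H_1(X)\to\widetilde H_0(L_t)\to\widetilde H_0(X^+)\oplus\widetilde H_0(X^-)=0\]
shows that $L_t$ is connected.

All but countably many points of $L_t$ lie in triangles, and $|f(\sigma)\cap J|=\osc_\sigma f_J$ for each triangle $\sigma$. Hence $|f(L_t)\cap J|\leq m(t)$. Finally,
\[\int_I m(t)\,dt=\sum_\sigma(\osc_\sigma u_I)(\osc_\sigma f_J).\]
The oscillation on a triangle is attained on one of its edges, and an edge lies in at most $\Delta$ triangles. H\"older's inequality completes the proof.
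\end{proof}

\begin{corollary}\label{cor.rectangle}
Let $u$ and $v$ be potentials, and let $I\subseteq[0,\max u]$ and $J\subseteq[0,\max v]$ be closed intervals. Suppose that for all interior points $t$ of $I$ and $s$ of $J$, the function $v$ takes values both above and below $s$ on $L_t$. Then $|I|\,|J|\leq\Delta^2$.
\end{corollary}

\begin{proof}
For almost every $t\in I$ the set $L_t$ is connected, so $v(L_t)$ contains the interior of $J$. Lemma~\ref{lem.area} with $p=q=2$ and Lemma~\ref{lem.potential}(iii) give $|I|\,|J|\leq\Delta|I|^{1/2}|J|^{1/2}$.
\end{proof}

One consequence is that the current from $x$ to $y$ is small far away from an $R$-geodesic joining them.

\begin{lemma}\label{lem.decay}
If $z$ and $z'$ are adjacent, then for all $x,y\in V$,
\[|u_{xy}(z)-u_{xy}(z')|\cdot\bigl((x|y)_z-1\bigr)\leq\Delta^2 .\]
\end{lemma}

\begin{proof}
We may assume that $\lambda=(x|y)_z>1$. Put $u=u_{xy}$ and $v=u_{zx}$. Let $I$ be the interval between $u(z)$ and $u(z')$, and let $J=[1,\lambda]$. Take interior points $t\in I$ and $s\in J$.

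The set $L_t$ meets the edge $zz'$, on which $v\leq 1<s$. On the other hand $v(x)\geq v(y)=\lambda>s$, so $x$ and $y$ are joined by a path in $\{v>s\}$. This path meets $L_t$ too. Corollary~\ref{cor.rectangle} now applies.
\end{proof}

\begin{duplicate}{thm.gap}
Let $\Gamma$ be a triangulated graph with degrees at most $\Delta$.
\begin{enumerate}[(a)]
\item The metric $R$ on the vertices of $\Gamma$ is $\Delta$-hyperbolic.
\item If $R(x,y)/\log d(x,y)\to\infty$ as $d(x,y)\to\infty$, then $\Gamma$ is hyperbolic and $R\geq cd$ for some $c>0$.
\end{enumerate}
\end{duplicate}

\begin{proof}
(a) Put $\alpha=(x|z)_w$ and $\beta=\min\{(x|y)_w,(y|z)_w\}$, and suppose that $\alpha<\beta$. The potentials $u=u_{wx}$ and $v=u_{wz}$ take the following values.
\[
\begin{array}{c|cccc}
 & w & x & y & z\\ \hline
u & 0 & \geq\beta & \geq\beta & \alpha\\
v & 0 & \alpha & \geq\beta & \geq\beta
\end{array}
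\]
Let $s,t\in(\alpha,\beta)$. By Lemma~\ref{lem.potential}(ii) there is a path from $w$ to $x$ in $\{v<s\}$, and a path from $z$ to $y$ in $\{v>s\}$. Both meet $L_t$. Corollary~\ref{cor.rectangle} with $I=J=[\alpha,\beta]$ gives $\beta-\alpha\leq\Delta$.

(b) Consider vertices $x_0,\dots,x_n$ with $d(x_k,x_{k+1})\leq 4$ for all $k$. Put $h_k=R(x_0,x_k)$, so that $|h_{k+1}-h_k|\leq 4$. For $i<j$ define the \emph{excess}
\[\exc(i,j)=h_i+h_j-2\min_{i\leq k\leq j}h_k .\]
Since $(x_k|x_{k+1})_{x_0}\geq\min\{h_k,h_{k+1}\}-2$, part (a) and \eqref{eq.chain} give
\[\exc(i,j)\geq R(x_i,x_j)-4-2\Delta\lceil\log_2(j-i)\rceil .\]
Call $[i,j]$ \emph{straight} if $d(x_i,x_j)\geq(j-i)/3-1$. By hypothesis, the excess of a straight interval tends to infinity with its length, uniformly in the sequence. So there are integers $L\geq N\geq 1$, depending only on $\Gamma$, such that every straight interval satisfies
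\begin{equation}\label{eq.excess}
\exc(i,j)>8\ \text{ if }j-i\geq N,\qquad \exc(i,j)>8N\ \text{ if }j-i\geq L.
\end{equation}

Suppose that $\Gamma$ is not hyperbolic. Apply Theorem~\ref{thm.loops} with $2L+4$ in place of $L$. Put $n=\lfloor a\rfloor$, and let $x_k$ be a vertex nearest to $\gamma(ka/n)$, with $x_n=x_0$. Then $n>L$, consecutive vertices are at distance at most $4$, and all intervals of length at most $L$ are straight.

Let $h_l$ be the maximum of the $h_k$, and let $[i,j]$ be the largest interval containing $l$ on which $h_k\geq h_l-4N$. Its subintervals have excess at most $8N$, so $j-i<L$ by \eqref{eq.excess}. In particular $[i,j]\neq[0,n]$, which forces $h_l-4N>0$. As $h_0=h_n=0$, we get $0<i$ and $j<n$. By maximality, $h_{i-1}$ and $h_{j+1}$ are less than $h_l-4N$. Hence $j-i\geq N$ and $\exc(i,j)<8$, contradicting \eqref{eq.excess}. So $\Gamma$ is hyperbolic.

Now let $x_0,\dots,x_n$ be a geodesic in $\Gamma$, so that all intervals are straight. Call $i$ \emph{low} if $h_i\leq h_k$ for all $k\geq i$. The indices $0$ and $n$ are low, and $\exc(i,j)=h_j-h_i$ whenever $i$ is low.

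If $i<j$ are consecutive low indices, then $j$ is the first index at which $h$ attains its minimum on $[i+1,n]$. Thus $h_j\leq h_{i+1}\leq h_i+1$, and $j-i<N$ by \eqref{eq.excess}. Consequently, for each low $i\leq n-2N$ there is a low $j$ with $N\leq j-i\leq 2N$, and \eqref{eq.excess} gives $h_j>h_i+8$. It follows that $R(x_0,x_n)\geq 8\lfloor n/(2N)\rfloor$. Since $R\geq 1/\Delta$ on distinct vertices, we conclude that $R\geq cd$.
\end{proof}

\subsection{Small Poincar\'e profiles}\label{sec.profiles}
The profile concerns uniform measures on finite subgraphs. We first pass to arbitrary measures, which we simulate by attaching trees. The idea of finding trees in non-amenable graphs is due to Benjamini and Schramm \cite{BS}, and Step~2 below is Maz'ya's truncation method \cite{Maz}.

\begin{prop}\label{prop.spread}
Let $\Gamma$ be a Cayley graph of a non-amenable group, let $1<p\leq 2$, and suppose that $\Lambda^p_\Gamma(r)\lesssim r^{1-1/p}$. There are $\eta,\kappa>0$ with the following property. For every probability measure $\nu$ on $V$ with $\max_x\nu(x)\leq\eta$, there is a bounded function $F\colon V\to\RR$ such that
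\begin{equation}\tag{$\star$}\label{eq.star}
\|\nabla F\|_p\leq 1\qquad\text{and}\qquad\int|F-c|\,d\nu\geq\kappa\quad\text{for all }c\in\RR.
\end{equation}
\end{prop}

\begin{proof}
Let $\Gamma^+$ be obtained from $\Gamma$ by joining each vertex $x$ to the root of its own infinite binary tree $\{x\}\times\{0,1\}^*$. By non-amenability and Hall's marriage theorem, there are three injections $\phi_0,\phi_1,\phi_2\colon V\to V$ with disjoint images which move points a bounded distance. Define a map $\phi$ from the vertices of $\Gamma^+$ to $V$ by
\[\phi(x)=x,\qquad\phi(x,\emptyset)=\phi_2(x),\qquad\phi(x,wi)=\phi_i(\phi(x,w))\quad(i=0,1).\]
This map is Lipschitz, and it is injective on the union of the trees, so it is regular. By (P1) there is $C$ with $\Lambda^p_{\Gamma^+}(r)\leq Cr^{1-1/p}$ for all $r$.

For a probability measure $\mu$, write $\dev_\mu f=\min_{c\in\RR}\|f-c\|_{L^p(\mu)}$. If $f$ has mean zero, then $\dev_\mu f\geq\frac12\|f\|_{L^p(\mu)}$. Put $a=1/(4C)$. Then every finite connected subgraph of $\Gamma^+$ with at least two vertices, equipped with its uniform probability measure $\mu$, carries a function $f$ with
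\begin{equation}\label{eq.test}
\|\nabla f\|_p=1\qquad\text{and}\qquad\dev_\mu f\geq 2a.
\end{equation}
Set $\eta=\frac14(a/6)^p$. In the first two steps, $\nu$ is a finitely supported probability measure on $V$ with atoms at most $2\eta$.

\smallskip
\emph{Step 1. There is $f\colon V\to\RR$ with $\|\nabla f\|_p\leq 1$ and $\dev_\nu f\geq a$.}

Let $B$ be a ball about the identity which contains the support of $\nu$. Form $\Omega\subseteq\Gamma^+$ by adding to $B$, at each $x$, the first $n_x=\lceil n\nu(x)\rceil$ vertices of the tree at $x$ in breadth-first order. Let $\mu$ be the uniform measure on $\Omega$, and let $\pi\colon\Omega\to B$ collapse the trees. Then $\pi_*\mu\to\nu$ as $n\to\infty$, so for large $n$ the atoms of $\pi_*\mu$ are at most $4\eta$.

A vertex of depth $k\geq 0$ in the finite tree at $x$ has at most $2^{1-k}n_x$ descendants, itself included. These have $\mu$-measure at most $2^{1-k}\cdot4\eta$. Take $f$ on $\Omega$ as in \eqref{eq.test}. Write $f(z)-f(\pi z)$ as the sum of the increments along the path from $\pi z$ to $z$, and group the increments by depth. Minkowski's inequality gives
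\[\|f-f\circ\pi\|_{L^p(\mu)}\leq\sum_{k\geq 0}\bigl(2^{1-k}\cdot 4\eta\bigr)^{1/p}\leq 6(4\eta)^{1/p}=a.\]
Hence $\dev_{\pi_*\mu}(f|_B)\geq a$. Subtract a constant so that $f(1)=0$; then $|f(x)|\leq d(1,x)$ on $B$. Take a pointwise subsequential limit as $n\to\infty$, and then another as $B$ exhausts $\Gamma$. The limit is the required function.

\smallskip
\emph{Step 2. With $K=2(4/a)^p$, there is $g\colon V\to[0,1]$ such that}
\[\nu(g=0)\geq\tfrac12,\qquad\nu(g=1)>0,\qquad\|\nabla g\|_p^p\leq K\,\nu(g=1).\]

Take $f$ from Step 1. After adding a constant and possibly changing sign, $0$ is a median of $f$ and $\int f_+^p\,d\nu\geq a^p/2$. For $k\in\ZZ$ put $f_k=f_{[2^k,2^{k+1}]}$. Since $\sum_k|\nabla f_k|\leq|\nabla f|$, we have
\[\sum_k\|\nabla f_k\|_p^p\leq 1\leq\frac{2}{a^p}\int f_+^p\,d\nu\leq K\sum_k 2^{kp}\,\nu(f\geq 2^{k+1})<\infty.\]
So there is $k$ with $\nu(f\geq 2^{k+1})>0$ and $\|\nabla f_k\|_p^p\leq K2^{kp}\nu(f\geq 2^{k+1})$. Take $g=2^{-k}f_k-1$.

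\smallskip
\emph{Step 3. Conclusion.}

Let $\nu$ be any probability measure with atoms at most $\eta$. Choose a finite set $W_0$ with $\nu(W_0)\geq\frac34$. As long as $\nu(W_i)\geq\frac12$, apply Step 2 to $\nu$ conditioned on $W_i$. Call the resulting function $g_i$, and put
\[A_i=W_i\cap\{g_i=1\},\qquad B_i=W_i\cap\{g_i=0\},\qquad W_{i+1}=W_i\setminus A_i.\]
The process stops because each $A_i$ is non-empty. The sets $A_i$ are disjoint, and their total measure is at least $\frac14$. Also $\nu(B_i)\geq\frac14$ and $\|\nabla g_i\|_p^p\leq 2K\nu(A_i)$.

Let $F=\sum_i\pm g_i$ with independent uniform signs. For real numbers $t_i$, Jensen's inequality and $p\leq 2$ give
\[\EE\Bigl|\sum\pm t_i\Bigr|^p\leq\Bigl(\sum t_i^2\Bigr)^{p/2}\leq\sum|t_i|^p,\qquad\EE\Bigl|\sum\pm t_i\Bigr|\geq\max|t_i|.\]
Put $b=(2K)^{1/p}$ and $S(F)=\iint|F(x)-F(y)|\,d\nu(x)\,d\nu(y)$. Then
\[\EE\|\nabla F\|_p\leq b\qquad\text{and}\qquad\EE\, S(F)\geq\sum_i\nu(A_i)\nu(B_i)\geq\tfrac1{16}.\]
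So some choice of signs has $S(F)>\|\nabla F\|_p/(32b)$. This $F$ is not constant, and we rescale it so that $\|\nabla F\|_p=1$. Since $S(F)\leq 2\int|F-c|\,d\nu$ for all $c$, we may take $\kappa=1/(64b)$.
\end{proof}

The first application uses the homogeneity of $\Gamma$ but not finite presentation.

\begin{prop}\label{prop.proper}
Under the hypotheses of Proposition~\ref{prop.spread}, $R(x,y)\to\infty$ as $d(x,y)\to\infty$.
\end{prop}

\begin{proof}
If not, then by translation there are a vertex $o$ and distinct vertices $y_n$ with $R(o,y_n)$ bounded. Pass to a subsequence along which $u_{oy_n}$ converges weakly to a function $u$ of finite energy with $u(o)=0$. By \eqref{eq.potential}, for every $f$ of finite energy the limit $f(\infty)=\lim_n f(y_n)$ exists, and
\begin{equation}\label{eq.infinity}
\langle\nabla u,\nabla f\rangle=f(\infty)-f(o).
\end{equation}

Put $\tau=u(\infty)=\|\nabla u\|_2^2$. Testing \eqref{eq.infinity} against $\one_{\{o\}}$ shows that $\tau>0$. Testing against $(u-\tau)_+$ shows that $u\leq\tau$. Testing against $\one_{\{x\}}$ shows that $u$ is harmonic at each $x\neq o$. So the set $\{u=\tau\}$, which does not contain $o$, contains all neighbours of its points. Therefore $u<\tau$ on $V$.

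Orient the edges so that $\nabla u\geq 0$. For $0<s<\tau$ put
\[\chi=\frac{(u-s)_+}{\tau-s},\qquad\Sigma=\{e:u(e^+)>s\},\qquad\theta=\|\nabla u\|_{\ell^2(\Sigma)}.\]
Since $u<\tau$, we have $\theta\to 0$ as $s\to\tau$. Define
\[\nu(x)=\sum_{e^-=x}\nabla u(e)\,\nabla\chi(e).\]
Its total mass is $\chi(\infty)-\chi(o)=1$ by \eqref{eq.infinity}. As $0\leq\nabla\chi\leq\one_\Sigma$, it is a probability measure with atoms at most $\Delta\theta$. Choose $s$ so that $\Delta\theta\leq\eta$ and $\theta<\kappa$.

Let $F$ satisfy \eqref{eq.star} for $\nu$. Then $\|\nabla F\|_2\leq 1$, so we may define $f=|F-F(\infty)|$. Both $f$ and $\chi$ are bounded, so $f\chi$ has finite energy. It vanishes at $o$ and at $\infty$, whence $\langle\nabla u,\nabla(f\chi)\rangle=0$. The product rule
\[\nabla(f\chi)(e)=f(e^-)\nabla\chi(e)+\chi(e^+)\nabla f(e)\]
now gives
\[\kappa\leq\int f\,d\nu=-\sum_{e\in\Sigma}\chi(e^+)\,\nabla u(e)\,\nabla f(e)\leq\theta\,\|\nabla f\|_2\leq\theta,\]
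a contradiction.
\end{proof}

The second application is where $p<2$ is needed.

\begin{prop}\label{prop.edge}
Assume the hypotheses of Proposition~\ref{prop.spread}, and also that $p<2$ and that $\Gamma$ is triangulated. There is $\epsilon>0$ such that, for every potential $u=u_{xy}$ and every interval $I=[s,s+1]\subseteq[0,R(x,y)]$, some edge $e$ satisfies $\nabla u_I(e)\neq 0$ and $|\nabla u(e)|\geq\epsilon$.
\end{prop}

\begin{proof}
Let $q>2$ be conjugate to $p$, and write $\theta=(3\epsilon^{q-2})^{1/q}$. Choose $\epsilon>0$ so small that
\[\Delta\epsilon^2\leq\eta\qquad\text{and}\qquad(\Delta+3)\theta<\kappa.\]
Orient the edges so that $\nabla u\geq 0$, and let $\Sigma=\{e:\nabla u_I(e)\neq 0\}$. Suppose that $\nabla u<\epsilon$ on $\Sigma$.

At the endpoints of an edge in $\Sigma$, the function $u$ takes values in $[s-1,s+2]$. Applying Lemma~\ref{lem.potential}(iii) to the intersection of this interval with $[0,R(x,y)]$, we obtain $\|\nabla u\|_{\ell^2(\Sigma)}^2\leq 3$. Hence
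\begin{equation}\label{eq.small}
\|\nabla u_I\|_q\leq\|\nabla u\|_{\ell^q(\Sigma)}\leq\theta.
\end{equation}
By Lemma~\ref{lem.potential}(iii) again,
\[\nu(z)=\sum_{e^-=z}\nabla u(e)\,\nabla u_I(e)\]
is a probability measure. Its atoms are at most $\Delta\epsilon^2$. Let $F$ satisfy \eqref{eq.star} for $\nu$. We shall show that $F$ is nearly constant along one path through all the levels in $I$, and nearly constant on most level sets.

The \emph{variation} of a path is the sum of $|\nabla F|$ over its edges. Let $\ell(z)$ be the infimum of the variations of the paths from $\{u\leq s\}$ to $z$, and let $\ell_0$ be the infimum of $\ell$ on $\{u\geq s+1\}$. The function $f=\min\{\ell,\ell_0\}$ satisfies $|\nabla f|\leq|\nabla F|$. It equals $0$ on $\{u\leq s\}$ and $\ell_0$ on $\{u\geq s+1\}$, so $\nabla u\cdot\nabla f$ vanishes outside $\Sigma$. By \eqref{eq.potential} and \eqref{eq.small},
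\[\ell_0=f(y)-f(x)=\langle\nabla u,\nabla f\rangle\leq\theta.\]
Thus some path from $\{u\leq s\}$ to $\{u\geq s+1\}$ has variation at most $2\theta$. Let $c$ be the value of $F$ at its initial vertex. This path meets $L_t$ for every $t\in I$.

Apply Lemma~\ref{lem.area} to $F$ with $J=\RR$. By \eqref{eq.small} we have $\int_I m\leq\Delta\theta$. For almost every $t\in I$, the set $F(L_t)$ is an interval of length at most $m(t)$, so $|F-c|\leq m(t)+2\theta$ on $L_t$. For such $t$, every edge $e$ crossing $t$ satisfies
\[|F(e^-)-c|\leq|\nabla F(e)|+m(t)+2\theta.\]
The set of $t\in I$ crossed by $e$ has measure $\nabla u_I(e)\leq 1$. Multiply the last inequality by $\nabla u(e)$, sum over the edges crossing $t$, and integrate over $I$. By Lemma~\ref{lem.potential}(iv),
\[\int|F-c|\,d\nu\leq\sum_{e\in\Sigma}\nabla u(e)\,|\nabla F(e)|+\int_I\bigl(m(t)+2\theta\bigr)\,dt\leq(\Delta+3)\theta<\kappa.\]
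This contradicts \eqref{eq.star}.
\end{proof}

Amenable groups are handled by a standard isoperimetric argument.

\begin{lemma}\label{lem.amenable}
If $G$ is a finitely generated amenable group with $\sep_G(r)\lesssim r^\alpha$ for some $0<\alpha<1/2$, then $G$ is virtually cyclic.
\end{lemma}

\begin{proof}
Assume that $G$ is infinite, and fix a large $m$. Take a F{\o}lner set of size $n$ whose edge boundary has size at most $nm^{\alpha-1}$. While it has a component with more than $m$ vertices, delete a smallest set which cuts that component into pieces of at most half its size.

The components with sizes in $(2^jm,2^{j+1}m]$ that arise are pairwise disjoint. So the number of deleted vertices is at most
\[\sum_{j\geq 0}\frac{n}{2^jm}\cdot C_1(2^{j+1}m)^\alpha\leq C_2\,nm^{\alpha-1}\leq\frac n2.\]
By averaging, some remaining component $A$ has $|A|\leq m$ and edge boundary $|\partial A|\leq C_3m^{\alpha-1}|A|$.

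The inequality of Coulhon and Saloff-Coste \cite{CSC} states that $|\partial A|\geq|A|/(C_4\rho)$ whenever the ball $B_\rho$ has at least $2|A|$ elements. Taking $m=\lfloor|B_\rho|/2\rfloor$ gives $|B_\rho|\leq C_5\rho^{1/(1-\alpha)}$. Thus $G$ has subquadratic growth. It is virtually nilpotent by \cite{Gro81}, and hence virtually cyclic.
\end{proof}

\begin{prop}\label{prop.linear}
If $G$ is finitely presented and $p_\Lambda(G)<2$, then $R\geq cd$ on $G$ for some $c>0$.
\end{prop}

\begin{proof}
Choose a triangulated Cayley graph $\Gamma$. By (P3) there is $p\in(1,2)$ with $\Lambda^p_\Gamma(r)\lesssim r^{1-1/p}$. Since $R\geq 1/\Delta$ on distinct vertices, it suffices to bound $d$ by an affine function of $R$.

If $G$ is amenable, then it is virtually cyclic by (P2) and Lemma~\ref{lem.amenable}. We may assume that it is infinite, and choose a quasi-isometry $f\colon G\to\ZZ$. Let $I$ be the interval between $f(x)$ and $f(y)$. Then $\|\nabla f_I\|_2^2\leq C|I|$, so $R(x,y)\geq|I|/C$, as required.

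Suppose that $G$ is non-amenable. Take $\epsilon$ from Proposition~\ref{prop.edge}, and put $D=1+\Delta^2/\epsilon$. Let $R(x,y)\geq D+3$ and $u=u_{xy}$. Apply Proposition~\ref{prop.edge} to $I=[D+2,D+3]$, and let $z$ be the endpoint of the resulting edge at which $u$ is smaller. Then $D+1\leq u(z)\leq D+3$, and $(x|y)_z\leq D$ by Lemma~\ref{lem.decay}. By Lemma~\ref{lem.potential}(i),
\begin{align*}
R(x,z)&=u(z)+(x|y)_z\leq 2D+3,\\
R(z,y)&=R(x,y)-u(z)+(x|y)_z\leq R(x,y)-1.
\end{align*}
By iteration, any two vertices $x,y$ are joined by a chain of at most $R(x,y)+1$ steps, each of resistance at most $2D+3$. By Proposition~\ref{prop.proper}, each step has length at most some constant $M$ in the word metric. Hence $d(x,y)\leq M(R(x,y)+1)$.
\end{proof}

\begin{duplicate}{thm.main}
A finitely presented group $G$ with $p_\Lambda(G)<2$ is hyperbolic.
\end{duplicate}

\begin{proof}
By Proposition~\ref{prop.linear}, a triangulated Cayley graph of $G$ satisfies the hypothesis of Theorem~\ref{thm.gap}(b).
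\end{proof}

Proposition~\ref{prop.proper} remains valid at $p=2$. So a non-amenable finitely presented group with $\Lambda^2_G(r)\lesssim r^{1/2}$ still carries an invariant hyperbolic metric with finite balls, namely $R$. We expect that copies of $\ZZ^2$ are the only way in which Proposition~\ref{prop.edge} can fail for such a group.

\begin{conjecture}
A finitely presented group with $\Lambda^2_G(r)\lesssim r^{1/2}$ is hyperbolic relative to a finite, possibly empty, family of virtually $\ZZ^2$ subgroups.
\end{conjecture}

\subsection{The groups below the threshold}\label{sec.class}

\begin{duplicate}{thm.class}
For an infinite finitely presented group $G$, the following are equivalent.
\begin{enumerate}[(1)]
\item $p_\Lambda(G)<2$.
\item $R(1,g)/\log|g|\to\infty$ as $|g|\to\infty$.
\item There is $c>0$ such that $R(1,g)\geq c|g|$ for all $g\in G$.
\item $G$ is hyperbolic and $\partial G$ has conformal dimension less than $2$.
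\end{enumerate}
\end{duplicate}

\begin{proof}
None of the conditions depends on the generating set, so we work in a triangulated Cayley graph. By Theorem~\ref{thm.gap}(b), conditions (2) and (3) are equivalent and imply that $G$ is hyperbolic. Proposition~\ref{prop.linear} shows that (1) implies (3), and (C1) shows that (4) implies (1). It remains to deduce from (3) that $\Confdim\partial G<2$.

Suppose first that $G$ is one-ended. The hyperbolic space $(G,R)$ embeds isometrically in a geodesic hyperbolic space \cite[Theorem~4.1]{BoS}, and by (3) this gives a quasi-isometric embedding of the Cayley graph. Such embeddings preserve Gromov products up to multiplicative and additive constants \cite[Chapter~5]{GH}. Hence, if $y\to\xi\in\partial G$ and $y'\to\xi'\in\partial G$, then $(y|y')_z$ tends to infinity when $\xi=\xi'$ and stays bounded otherwise.

Let $z,z'$ be adjacent. By \eqref{eq.potential} and Lemma~\ref{lem.decay}, whenever $(y|y')_z>1$ we have
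\[|u_{zz'}(y)-u_{zz'}(y')|=|\langle\nabla u_{zz'},\nabla u_{yy'}\rangle|=|u_{yy'}(z)-u_{yy'}(z')|\leq\frac{\Delta^2}{(y|y')_z-1}.\]
So $u_{zz'}$ extends continuously to $G\cup\partial G$. Up to a constant, every potential is a finite sum of such functions, and so extends continuously as well.

Let $\xi\neq\xi'$ be boundary points, and recall that $u_{1y}(y')=(y|y')_1$. As $y\to\xi$, the value $u_{1y}(\xi)$ tends to infinity, whereas $u_{1y}(\xi')$ stays bounded. Thus potentials separate the points of $\partial G$. They have finite energy, so $\Confdim\partial G<2$ by (C2).

In general, Dunwoody's theorem \cite{Dun} expresses $G$ as a finite graph of groups with finite edge groups, whose vertex groups are finite or one-ended. A one-ended vertex group $H$ is quasiconvex, hence hyperbolic and undistorted. Choose a generating set of $G$ that contains one of $H$. Restriction to $H$ does not increase energy, so resistance in $H$ is at least resistance in $G$. Therefore $H$ satisfies (3), and $\Confdim\partial H<2$ by the previous case. Now (C3) completes the proof.
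\end{proof}

\end{document}
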